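\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\bH{\mathbb H} \def\bG{\mathbb G} \def\bR{\mathbb R} \def\bC{\mathbb C}
\def\cI{\mathcal I} \def\cK{\mathcal K} \def\cN{\mathcal N} \def\cL{\mathcal L}
\def\l{\lambda} \def\D{\Delta} \def\e{\varepsilon} \def\k{\kappa}
\def\wt{\widetilde} \def\wh{\widehat} \def\ov{\overline}
\def\im{{\rm Im}\,} \def\tr{{\rm tr}\,} \def\rank{{\rm rank}\,} \def\dom{{\rm dom}\,}
\def\Tmi{T_{\min}} \def\tma{\mathcal T_{\max}} \def\Nac{N_{\rm ac}}
\def\LI{L^2_\Delta(\mathcal I)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Subordinate solutions and spectral multiplicity]
{On subordinate solutions and spectral multiplicity of first-order symmetric systems}
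\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine spectral properties of a first-order symmetric system $Jy'-B(t)y=\l\D(t)y$ of size $n$ from its solutions for real $\l$. For arbitrary coefficients, signature and deficiency indices $n_\pm$ we show that the solutions are of three kinds: decaying, bounded and growing, in an intrinsic norm and in measure with respect to $\l$. The multiplicity of the absolutely continuous spectrum equals $n-\min\{n_+,n_-\}-s(\l)$, where $s(\l)$ is the dimension of the space of decaying solutions. For balanced systems we obtain a pointwise subordinacy theory of Gilbert--Pearson type, which includes the singular spectrum. This class contains all limit point Sturm--Liouville equations, as well as matrix equations and equations of any order with bounded coefficients. An example shows that the classical notion of subordinacy gives a wrong answer for general systems. Finally, we show that a perturbation of order $t^{-1}\log t$ can destroy the whole absolutely continuous spectrum of a Schr\"odinger operator. This disproves a conjecture of Kiselev, Last and Simon.
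\end{abstract}
\maketitle

\section{Introduction}
Let $\bH$ be a Hilbert space of dimension $n<\infty$ and let $J$ be an operator in $\bH$ with $J^*=J^{-1}=-J$. Put
\[
[\xi,\eta]:=-i(J\xi,\eta),\qquad \bH_\pm:=\ker(J\mp iI),\qquad p:=\dim\bH_+,\quad q:=\dim\bH_- .
\]
The Hermitian form $[\cdot,\cdot]$ is positive on $\bH_+$ and negative on $\bH_-$. On an interval $\cI=[a,b)$ we consider the symmetric system
\begin{equation}\label{1.1}
Jy'-B(t)y=\D(t)f
\end{equation}
with locally integrable coefficients $B=B^*$ and $\D\ge0$, together with the equation
\begin{equation}\label{1.2}
Jy'-B(t)y=\l\D(t)y .
\end{equation}
The system is always assumed to be definite: no nontrivial solution of \eqref{1.2} satisfies $\D y=0$ a.e. It is Hamiltonian if $p=q$, while differential equations of odd order lead to $p\ne q$. We denote by $Y(t,\l)$ the fundamental solution with $Y(a,\l)=I$, by $\Tmi$ the minimal relation in $\LI$, and by $n_\pm$ its deficiency indices \cite{BHSW,LM}.

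Albeverio, Malamud and Mogilevskii \cite{AMM} associated with such a system, in the case $n_-\le n_+$, a Titchmarsh--Weyl function and a spectral function, and proved the eigenfunction expansion. The type and the multiplicity of the spectrum are thus encoded in the boundary values of a matrix Nevanlinna function. These values are rarely known, whereas solutions for real $\l$ can often be estimated.

For second order equations the passage from solutions to the spectrum is provided by the theory of Gilbert and Pearson \cite{GP}. A solution $u\ne0$ is subordinate in their sense if
\begin{equation}\label{1.3}
\|u\|_{[a,t]}/\|v\|_{[a,t]}\to0\quad (t\to b)
\end{equation}
for every solution $v$ independent of $u$. In the limit point case the absolutely continuous spectrum is carried by the points at which there is no such solution. The singular spectrum is carried by the points at which a subordinate solution satisfies the boundary condition. The theory was developed further by Gilbert \cite{Gil}, Jitomirskaya and Last \cite{JL}, and Last and Simon \cite{LS}.

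For $n>2$ the results known to us concern particular classes. For ergodic operators on a strip Kotani and Simon \cite{KS} expressed the absolutely continuous multiplicity through Lyapunov exponents. Higher order equations with controlled asymptotics of solutions were treated in \cite{Rem,BHR}, and finite range operators with partially hyperbolic cocycles in \cite{WXZ}. For block Jacobi matrices Moszy\'nski and \'Swiderski \cite{MS} gave sufficient conditions for absolute continuity. The closest earlier work is that of Oliveira and Carvalho \cite{OC}, who extended the Last--Simon criterion, with multiplicities, to a class of limit point block Jacobi matrices. We consider the following problems:

$\bullet$ to compute the absolutely continuous multiplicity of an arbitrary system \eqref{1.1} from its solutions for real $\l$;

$\bullet$ to find a notion of subordinacy that describes both parts of the spectrum;

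$\bullet$ to decide whether the multiplicity is stable under square integrable perturbations.

If $n_+=n_-$, let $\wt T$ be any self-adjoint extension of $\Tmi$ in $\LI$. If $n_+\neq n_-$, we first adjoin $|n_+-n_-|$ uncoupled scalar equations $\pm iy'=f$ on a half-line, with the sign that equalizes the indices. We denote by $\Nac(\l)$ the multiplicity function of the absolutely continuous part of (the operator part of) $\wt T$. When the Fourier transform of \cite{AMM} is unitary, $\Nac(\l)$ is the rank of the derivative of the spectral function.

To measure solutions we need a norm that is not affected by changes of the dependent variable. The subspaces
\[
\bH_+(t):=Y(t,i)\bH_+,\qquad \bH_-(t):=Y(t,-i)\bH_-
\]
are positive and negative respectively, and they are $[\cdot,\cdot]$-orthogonal. Hence
\begin{equation}\label{1.4}
|\xi|_t^2:=[\xi_+,\xi_+]-[\xi_-,\xi_-],\qquad \xi=\xi_++\xi_-,\quad \xi_\pm\in\bH_\pm(t),
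\end{equation}
is a Hilbert norm on $\bH$. It does not depend on $\l$. We write $|u|_t$ for $|u(t)|_t$.

Let $d\omega=d\l/\pi(1+\l^2)$. A family of functions $F_t(\l)$ is called bounded in measure if $\sup_t\omega\{|F_t|>M\}\to0$ as $M\to\infty$. The symbol $[\perp]$ denotes the orthogonal complement with respect to $[\cdot,\cdot]$.

\begin{theorem}\label{th1}
For every system \eqref{1.1} there is a measurable family of subspaces $S(\l)\subset\bH$, defined for a.e. $\l\in\bR$, such that $S(\l)\subset W(\l):=S(\l)^{[\perp]}$ and the following holds. Let $\xi(\l)$ be a measurable vector function and $u_\l=Y(\cdot,\l)\xi(\l)$. Then, as $t\to b$:

{\rm(1)} $|u_\l|_t\to0$ in measure on the set where $\xi(\l)\in S(\l)$;

{\rm(2)} $|u_\l|_t$ and $1/|u_\l|_t$ are bounded in measure on the set where $\xi(\l)\in W(\l)\setminus S(\l)$;

{\rm(3)} $|u_\l|_t\to\infty$ in measure on the set where $\xi(\l)\notin W(\l)$.

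\noindent Moreover,
\begin{equation}\label{1.5}
\Nac(\l)=n-\min\{n_+,n_-\}-\dim S(\l)\quad\text{for a.e. }\l\in\bR .
\end{equation}
\end{theorem}

Statements (1)--(3) determine $S(\l)$ from the solutions. Formula \eqref{1.5} is a deterministic counterpart of the Kotani--Simon theorem, valid for all deficiency indices. Boundedness in measure cannot be replaced by boundedness for a.e. $\l$, even for $n=2$; see \cite{Av}.

We call a system \emph{uniform} if $b=\infty$, $\sup_t\int_t^{t+1}(\|B\|+\|\D\|)<\infty$, and
$\int_t^{t+1}(\D u,u)\ge c|u(t)|^2$ with some $c>0$, for all $t$ and all solutions $u$ of \eqref{1.2} with $\l=0$. Examples are matrix Dirac and Schr\"odinger equations with bounded potentials. So are symmetric quasi-differential equations of any order with bounded coefficients and boundedly invertible leading coefficient. For uniform systems the norms \eqref{1.4} are uniformly equivalent to the original norm (Remark \ref{rem4.2}).

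More generally, we call a system \emph{balanced} if there are points $a=t_0<t_1<\dots$, $t_k\to b$, such that the moduli of all eigenvalues of the matrices
\begin{equation}\label{1.6}
JG_k,\qquad G_k:=\int_{t_{k-1}}^{t_k}Y^*(t,0)\D(t)Y(t,0)\,dt ,
\end{equation}
lie between two positive constants. Uniform systems are balanced with $t_k=a+k$. Every limit point Sturm--Liouville equation is balanced as well, since one can choose $t_k$ so that $\det G_k=1$.

A solution $v$ of a balanced system with real $\l$ will be called \emph{tame} if
\[
\liminf_{k\to\infty}\ k^{-1}\|v\|^2_{[a,t_k]}<\infty .
\]
A solution $u$ will be called \emph{subordinate} if it is tame and $[u,v]=0$ for every tame solution $v$. (The number $[u(t),v(t)]$ does not depend on $t$.) For such $u$ the lower limit of the ratio \eqref{1.3} is zero whenever $[u,v]\ne0$.

\begin{theorem}\label{th2}
Let the system \eqref{1.1} be balanced. Then $n_+=q$, $n_-=p$, and the following holds.

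{\rm(1)} For a.e. $\l\in\bR$ a solution $u$ is tame if and only if $u(a)\in W(\l)$, and it is subordinate if and only if $u(a)\in S(\l)$. In particular, the subordinate solutions form a linear space of dimension $\max\{p,q\}-\Nac(\l)$.

{\rm(2)} Let $p=q$, and let $\wt T$ be given by the condition $y(a)\in\cL$, where $\cL=\cL^{[\perp]}$. Denote by $d(\l)$ the dimension of the span of the subordinate solutions with $u(a)\in\cL$. Then the set $\{\l:d(\l)>0\}$ has Lebesgue measure zero and carries the singular part of $\wt T$. The multiplicity of this part at $\l$ does not exceed $d(\l)$.
\end{theorem}

The case $p\ne q$ of statement (2) and the case of two singular endpoints are treated in Section \ref{s4}. We do not obtain a description of the singular spectrum for systems that are not balanced. For them the norms $\|u\|_{[a,t]}$ can be misleading. In Section \ref{s6} we construct a limit point system with maximal absolutely continuous multiplicity which has, for every real $\l$, a solution satisfying \eqref{1.3}.

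We turn to the third problem. Square integrable perturbations preserve the essential support of the absolutely continuous spectrum of free and periodic Schr\"odinger operators \cite{DK,Kil}. Kiselev, Last and Simon conjectured that this is true for every background potential (\cite{KLS}; see also \cite{BL}). Last \cite{Last} showed that decaying perturbations of bounded variation can destroy the absolutely continuous spectrum. The next theorem gives a much faster decay.

\begin{theorem}\label{th3}
Let $h$ be a positive function on $[0,\infty)$ with $h(t)\to\infty$. There are bounded real potentials $V_0,V_1$ tending to zero, with $0\le V_1(t)\le h(t)/(1+t)$, such that

{\rm(1)} for $-y''+V_0y$ on $[0,\infty)$ one has $\Nac(\l)=1$ for a.e. $\l>0$;

{\rm(2)} $-y''+(V_0+V_1)y$ has no absolutely continuous spectrum.

\noindent The same holds for discrete Schr\"odinger operators, with $(-2,2)$ in place of $(0,\infty)$.
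\end{theorem}

For $h(t)=\log(2+t)$ the perturbation belongs to $L^r$ for every $r>1$. So the conjecture is false, and the classical stability under integrable perturbations extends to no $L^r$ with $r>1$.

Some ideas in the proofs have scalar predecessors. Spectral bounds are converted into bounds for solutions by Fatou's lemma, as in \cite{LS}. The weak convergence of Schur functions in Section \ref{s3} is related to Khrushchev's approach to orthogonal polynomials \cite{Khr} and to the transmission criterion of \cite{BJLP}. As in \cite{Last}, the background in Theorem \ref{th3} consists of long periodic pieces.

\section{Preliminaries}
\subsection{Notations}
We write $(\cdot,\cdot)_\D$ and $\|\cdot\|_\D$ for the inner product and the norm in $\LI$, and $\|\cdot\|_I$ for the norm in $L^2_\D(I)$, $I\subset\cI$. The set of pairs $\{y,f\}$ of finite norm satisfying \eqref{1.1} is denoted by $\tma$. Values of bounded holomorphic functions at real points are their nontangential limits. We use the standard facts about matrix Nevanlinna functions collected in \cite{GT}.

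\subsection{Symmetric systems and boundary values}
If $\{y,f\}$ and $\{h,g\}$ satisfy \eqref{1.1} on $[s,t]$, then the Lagrange identity reads
\begin{equation}\label{2.1}
\int_s^t\bigl((\D f,h)-(\D y,g)\bigr)=i[y(t),h(t)]-i[y(s),h(s)] .
\end{equation}
In particular, a solution of \eqref{1.2} with $\l=z$ satisfies
\begin{equation}\label{2.2}
[y(t),y(t)]-[y(s),y(s)]=2\,\im z\,\|y\|^2_{[s,t]} .
\end{equation}
These identities imply the properties of $\bH_\pm(t)$ stated before \eqref{1.4}. Note also that
\begin{equation}\label{2.3}
|[\xi,\eta]|\le|\xi|_t|\eta|_t,\qquad \xi,\eta\in\bH .
\end{equation}

The following facts are known \cite{BHSW,Mog}. There are a finite dimensional Hilbert space $\cK=\cK_+\oplus\cK_-$ and a linear map $\Gamma_b:\dom\tma\to\cK$ such that
\[
\lim_{t\to b}[y(t),h(t)]=[\Gamma_by,\Gamma_bh],
\]
where $[\beta,\beta']:=(\beta_+,\beta_+')-(\beta_-,\beta_-')$ on $\cK$. The map
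\[
y\mapsto\wh y:=\{y(a),\Gamma_by\}\in\bG:=\bH\oplus\cK
\]
is surjective, and $n_+=q+\dim\cK_+$, $n_-=p+\dim\cK_-$.

We equip $\bG$ with the form $\langle\{\xi,\beta\},\{\xi',\beta'\}\rangle=[\beta,\beta']-[\xi,\xi']$. Its positive and negative parts are
\[
\bG_+=\bH_-\oplus\cK_+,\qquad \bG_-=\bH_+\oplus\cK_-,\qquad \dim\bG_\pm=n_\pm .
\]
Let $\pi:\bG\to\bH$ be the projection $\pi\{\xi,\beta\}=\xi$.

\subsection{The characteristic function}
Let $\cN(z)\subset\bG$ consist of the vectors $\wh y$, where $y$ is an $L^2_\D$-solution of \eqref{1.2} with $\l=z$. For $z\in\bC_+$ the space $\cN(z)$ has dimension $n_+$ and is positive by \eqref{2.2}. So it is the graph of a strict contraction $\Theta(z):\bG_+\to\bG_-$, which is holomorphic in $z$. By \eqref{2.1}, $\cN(\ov z)$ is the orthogonal complement of $\cN(z)$, that is, the graph of $\Theta(z)^*$.

For $e\in\bG_+$ let $\gamma(z)e$ be the solution with $\wh y=e+\Theta(z)e$. Then \eqref{2.1} gives
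\begin{equation}\label{2.4}
(\gamma(z)e,\gamma(\zeta)e)_\D=\frac{i}{z-\ov\zeta}\bigl(|e|^2-(\Theta(z)e,\Theta(\zeta)e)\bigr),\qquad z,\zeta\in\bC_+ .
\end{equation}
For a.e. real $\l$ let $\cN_+(\l)$ and $\cN_-(\l)$ be the graphs of $\Theta(\l)$ and $\Theta(\l)^*$. They are orthogonal complements of each other, and
\begin{equation}\label{2.5}
\cN_+(\l)\cap\cN_-(\l)=\{e+\Theta(\l)e:\ e\in\ker(I-\Theta(\l)^*\Theta(\l))\}.
\end{equation}

\begin{lemma}\label{lem2.1}
For $e\in\bG_+$ and $g\in\LI$ the function $F_g(z)=(\gamma(z)e,g)_\D$ belongs to $H^2(\bC_+)$, and
\begin{equation}\label{2.6}
\int_\bR|F_g(\l)|^2d\l\le2\pi|e|^2\|g\|_\D^2 .
\end{equation}
If $g$ has compact support, then $F_g(\l)=(u_\l,g)_\D$, where $u_\l=Y(\cdot,\l)\pi(e+\Theta(\l)e)$. The analogous statements hold for the lower half-plane and $\cN_-(\l)$.
\end{lemma}
\begin{proof}
In the order of positive definite kernels, \eqref{2.4} yields
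\[
F_g(z)\ov{F_g(\zeta)}\le\|g\|^2_\D(\gamma(z)e,\gamma(\zeta)e)_\D\le\|g\|_\D^2|e|^2\frac i{z-\ov\zeta}.
\]
Since $i/2\pi(z-\ov\zeta)$ is the reproducing kernel of $H^2(\bC_+)$, this proves \eqref{2.6}. The second statement follows from the continuity of $Y(t,z)$ in $z$.
\end{proof}

\begin{lemma}\label{lem2.2}
For a.e. $\l$ one has $\Nac(\l)=\max\{n_+,n_-\}-\dim(\cN_+(\l)\cap\cN_-(\l))$.
\end{lemma}
\begin{proof}
Adjoining the scalar equations borders $\Theta$ by zero rows or zero columns. This does not change $\dim\ker(I-\Theta^*\Theta)$, so we may assume that $n_+=n_-$.

Let $\wh y_\pm$ be the components of $\wh y$ in $\bG_\pm$. Then $\wt T$ is given by a condition $\wh y_-=U\wh y_+$ with unitary $U$. The maps $(\wh y_+-U^*\wh y_-)/\sqrt2$ and $i(\wh y_++U^*\wh y_-)/\sqrt2$ form a boundary triplet for $\Tmi^*$. The first of them has kernel $\wt T$, and the Weyl function is $M=i(I+U^*\Theta)(I-U^*\Theta)^{-1}$. Therefore
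\[
\im M=(I-\Theta^*U)^{-1}(I-\Theta^*\Theta)(I-U^*\Theta)^{-1}.
\]
The function $\det(I-U^*\Theta)$ is bounded and does not vanish in $\bC_+$, so its boundary values are nonzero a.e. Hence $\rank\im M(\l+i0)=\rank(I-\Theta(\l)^*\Theta(\l))$ a.e.

It is known \cite{BMN,BHS} that $\rank\im M(\l+i0)$ is the absolutely continuous multiplicity of $\wt T$ on the space of the simple part of $\Tmi$. It remains to show that the self-adjoint part of $\Tmi$ has trivial operator part $A$.

Let $y$ belong to a spectral subspace of $A$ for a bounded set. Then $\|A^ky\|_\D\le C^k\|y\|_\D$ and $\{A^ky,A^{k+1}y\}\in\Tmi$. Functions in $\dom\Tmi$ vanish at $a$. Hence $y=\mathcal V^kA^ky$ on $[a,t]$, where $\mathcal V$ is the Volterra operator that solves \eqref{1.1} with zero initial data. Since $\mathcal V$ is quasinilpotent in $L^2_\D[a,t]$, we get $y=0$. Now \eqref{2.5} completes the proof.
\end{proof}

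\section{Multiplicity of the absolutely continuous spectrum}\label{s3}
\subsection{The subspaces $W(\l)$ and $S(\l)$}
For a.e. $\l\in\bR$ put
\begin{equation}\label{3.1}
W(\l):=\pi\bigl(\cN_+(\l)+\cN_-(\l)\bigr),\qquad S(\l):=W(\l)^{[\perp]} .
\end{equation}
A vector $\xi$ is orthogonal to $W(\l)$ if and only if $\{\xi,0\}$ is orthogonal to both spaces $\cN_\pm(\l)$. Thus
\begin{equation}\label{3.2}
S(\l)=\{\xi\in\bH:\ \{\xi,0\}\in\cN_+(\l)\cap\cN_-(\l)\}\subset W(\l).
\end{equation}

The next proposition allows us to treat arbitrary deficiency indices. It says that the boundary values at $b$ are determined by the initial values, although solutions for real $\l$ need not be square integrable.

\begin{proposition}\label{pr3.1}
For a.e. $\l$ the map $\pi$ is injective on $\cN_+(\l)+\cN_-(\l)$. Consequently, \eqref{1.5} holds.
\end{proposition}
\begin{proof}
Let $\{h,g\}\in\tma$ with $h(a)=0$, and let $e\in\bG_+$. By \eqref{2.1},
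\[
zF_h(z)-F_g(z)=i[\Gamma_b\gamma(z)e,\Gamma_bh].
\]
Let $h_k,g_k$ be the truncations of $h,g$ to intervals $[a,b_k]$, where $b_k\to b$. By \eqref{2.6}, $F_{h_k}\to F_h$ and $F_{g_k}\to F_g$ in $L^2(\bR)$. The same holds for the lower half-plane. We let $e$ run through bases of $\bG_\pm$ and pass to a subsequence. Then for a.e. $\l$
\begin{equation}\label{3.3}
i[\beta,\Gamma_bh]=\lim_{k\to\infty}\bigl(\l(Y(\cdot,\l)\xi,h_k)_\D-(Y(\cdot,\l)\xi,g_k)_\D\bigr)
\end{equation}
whenever $\{\xi,\beta\}$ belongs to $\cN_+(\l)$ or to $\cN_-(\l)$. By linearity \eqref{3.3} holds on the sum of these spaces. We can choose finitely many $h$ such that the vectors $\Gamma_bh$ span $\cK$. Hence $\xi=0$ implies $\beta=0$, which proves the injectivity.

It follows that $n-\dim S(\l)=\dim W(\l)=n_++n_--\dim(\cN_+(\l)\cap\cN_-(\l))$. Comparing this with Lemma \ref{lem2.2} we obtain \eqref{1.5}.
\end{proof}

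\subsection{Bounded and decaying solutions}
\begin{proposition}\label{pr3.2}
If $\xi(\l)\in W(\l)$ is measurable, then $|Y(\cdot,\l)\xi(\l)|_t$ is bounded in measure.
\end{proposition}
\begin{proof}
It suffices to consider the solutions $u_\l$ of Lemma \ref{lem2.1} and their analogs for $\cN_-(\l)$. Indeed, $Y(\cdot,\l)\xi(\l)$ is a finite linear combination of them with measurable coefficients independent of $t$.

Let $\eta\in\bH_\pm(t)$, $|\eta|_t=1$. Then $\eta=h(t)$, where $h$ solves \eqref{1.2} with $\l=\pm i$ and $h(a)\in\bH_\pm$. By \eqref{2.2},
\[
|h(a)|^2+2\|h\|^2_{[a,t]}=1 .
\]
By \eqref{2.1},
\[
|[u_\l(t),\eta]|\le|u_\l(a)|+(1+\l^2)^{1/2}\Bigl|\int_a^t(\D u_\l,h)\Bigr| .
\]
Since $|u_\l(a)|\le\sqrt2|e|$, the bound \eqref{2.6} gives $\int|[u_\l(t),\eta]|^2d\omega\le C|e|^2$, with an absolute constant $C$. We sum this over $|\cdot|_t$-orthonormal bases of $\bH_+(t)$ and $\bH_-(t)$ and get $\int|u_\l|^2_t\,d\omega\le Cn|e|^2$.
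\end{proof}

\begin{proposition}\label{pr3.3}
If $\xi(\l)\in S(\l)$ is measurable, then $|Y(\cdot,\l)\xi(\l)|_t\to0$ in measure as $t\to b$.
\end{proposition}
\begin{proof}
We may assume that $\xi(\l)$ is bounded. Write $\xi(\l)=\xi_+(\l)+e(\l)$ with $\xi_+(\l)\in\bH_+$ and $e(\l)\in\bH_-$. Since $[\xi,\xi]=0$, we have $|\xi_+|=|e|$.

\emph{Step 1.} Let $\im z\ge0$. By \eqref{2.2} the $q$-dimensional space $Y(t,z)^{-1}\bH_-(t)$ is negative. So it is the graph of a contraction $r_t(z):\bH_-\to\bH_+$, holomorphic in $z$. For $e\in\bH_-$ the solution $y^t=Y(\cdot,z)(e+r_t(z)e)$ satisfies
\begin{equation}\label{3.4}
|e|^2-|r_t(z)e|^2=|y^t|_t^2+2\,\im z\,\|y^t\|^2_{[a,t]} .
\end{equation}
We claim that for $z=\l$ and $e=e(\l)$
\begin{equation}\label{3.5}
\int_\bR|y^t|^2_t\,d\omega\to0\qquad(t\to b).
\end{equation}

It suffices to prove this along a sequence $t\to b$ for which $r_t\to r$ locally uniformly in $\bC_+$. The boundary values then converge in the weak-$*$ topology of $L^\infty$. By \eqref{3.4} the solution $Y(\cdot,z)(e+r(z)e)$ is square integrable. Hence $e+r(z)e\in\pi\cN(z)$ for all $e\in\bH_-$ and $z\in\bC_+$. Since $\pi$ is injective on $\cN_+(\l)$, we may let $z\to\l$, and we obtain $e+r(\l)e\in W(\l)$ for a.e. $\l$.

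In particular, $e(\l)+r(\l)e(\l)$ is orthogonal to $\xi(\l)$. This means that $(r e,\xi_+)=|e|^2$ a.e. Therefore
\[
\int(r_te,\xi_+)\,d\omega\to\int|e|^2d\omega .
\]
On the other hand, \eqref{3.4} gives
\[
|y^t|^2_t\le2|e|(|e|-|r_te|)\le2\bigl(|e|^2-{\rm Re}\,(r_te,\xi_+)\bigr).
\]
This proves \eqref{3.5}.

\emph{Step 2.} Let $w(z):\bH_-\to\bH_+$ be the corresponding block of $\Theta(z)$. By \eqref{3.2}, $\xi_+(\l)=w(\l)e(\l)$.

For $e\in\bH_-$ the solution $y=\gamma(z)e$ has initial value $e+w(z)e$, and $\Gamma_by\in\cK_-$. So $[y(t),y(t)]\le0$ by \eqref{2.2}. The values at $t$ of these solutions therefore form the graph of a contraction $\rho_t(z):\bH_-(t)\to\bH_+(t)$. Similarly, the positive space $Y(t,z)\bH_+$ is the graph of a contraction $\rho'_t(z):\bH_+(t)\to\bH_-(t)$. Here the spaces $\bH_\pm(t)$ carry the norm $|\cdot|_t$. Both functions are holomorphic in $\bC_+$, and their boundary values describe the corresponding subspaces for a.e. real $\l$. Moreover, $\|\rho'_t(\l)\|<1$ for real $\l$, and $\rho'_t(i)=0$ by the definition of $\bH_+(t)$.

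Write $y(t)=y_-+\rho_ty_-$ with $y_-\in\bH_-(t)$. The solution $y-y^t$ has initial value in $\bH_+$, so its value at $t$ lies in the graph of $\rho'_t$. Since $y^t(t)\in\bH_-(t)$, this means that $y_--y^t(t)=\rho'_t\rho_ty_-$. For $z=\l$ and $e=e(\l)$ we obtain
\begin{equation}\label{3.6}
|Y(\cdot,\l)\xi(\l)|_t\le\sqrt2\,\|(I-\rho'_t(\l)\rho_t(\l))^{-1}\|\;|y^t|_t .
\end{equation}

The function $(I-\rho_t'\rho_t)^{-1}$ has positive real part in $\bC_+$ and equals $I$ at $z=i$. We apply Kolmogorov's weak type inequality \cite[Ch.~III]{Gar} to its quadratic forms and use polarization. This gives
\[
\omega\{\|(I-\rho'_t\rho_t)^{-1}\|>M\}\le C_n/M
\]
uniformly in $t$. Together with \eqref{3.5} and \eqref{3.6} this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Formula \eqref{1.5} is Proposition \ref{pr3.1}. Statement (1) and the first half of (2) follow from Propositions \ref{pr3.3} and \ref{pr3.2}, applied to $\xi(\l)$ multiplied by the indicator of the set in question.

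On the set where $\xi(\l)\notin S(\l)$ choose a measurable $\eta(\l)\in W(\l)$ with $[\xi,\eta]=1$. On the set where $\xi(\l)\notin W(\l)$ it can be chosen in $S(\l)$. By \eqref{2.1} and \eqref{2.3},
\[
1/|u_\l|_t\le|Y(\cdot,\l)\eta(\l)|_t .
\]
The same two propositions now give the second half of (2) and statement (3).
\end{proof}

\section{Subordinate solutions}\label{s4}
In this section the system is balanced and $\cI_k=[t_{k-1},t_k]$.

\subsection{Local estimates}
\begin{lemma}\label{lem4.1}
There are functions $g_{k,1},\dots,g_{k,2n}$, supported in $\cI_k$ and with uniformly bounded norms, that have the following property. For every compact set $K\subset\bC$ there is a constant $C$ such that for all $k$, all $\l\in K$ and all solutions $u$ of \eqref{1.2}:

{\rm(1)} $\|u\|^2_{\cI_k}\le C\sum_j|(u,g_{k,j})_\D|^2$;

{\rm(2)} there is a pair $\{f,\l f+g\}$ satisfying \eqref{1.1} on $\cI_k$ with
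\[
f(t_{k-1})=u(t_{k-1}),\qquad f(t_k)=0,\qquad \|f\|_{\cI_k}+\|g\|_{\cI_k}\le C\|u\|_{\cI_k}.
\]
Moreover, $\cK=\{0\}$, so that $n_+=q$ and $n_-=p$.
\end{lemma}
\begin{proof}
The matrix $G_k$ is positive definite. Diagonalizing it together with $[\cdot,\cdot]$, we find $Z_k$ such that $Z_k^*JZ_k=J$ and the eigenvalues of $G:=Z_k^*G_kZ_k$ are the moduli of the eigenvalues of $JG_k$. On $\cI_k$ we express all functions in the frame $Y(t,0)Z_k$. This preserves the form $[\cdot,\cdot]$ and turns \eqref{1.1} into
\[
Jy'=H(t)f,\qquad H\ge0,\qquad \int_{\cI_k}H=G,\qquad cI\le G\le CI .
\]
The norms are now taken with the weight $H$, and $\int_{\cI_k}\|H\|\le C$.

By Gronwall's inequality, $|u(t)|\le C|u(t_{k-1})|$ on $\cI_k$. By the equation and the Cauchy--Schwarz inequality, $|u(t)-u(t_{k-1})|\le C\|u\|_{\cI_k}$. Since $G\ge cI$, these bounds yield
\begin{equation}\label{4.1}
C^{-1}|u(t_{k-1})|\le\|u\|_{\cI_k}\le C|u(t_{k-1})| .
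\end{equation}

For $\xi\in\bH$ put
\[
g_\xi=-G^{-1}J\xi,\qquad h_\xi(t)=\xi+J^{-1}\Bigl(\int_{t_{k-1}}^tH\Bigr)g_\xi .
\]
Then $Jh_\xi'=Hg_\xi$, $h_\xi(t_{k-1})=\xi$, $h_\xi(t_k)=0$, and both functions have norm at most $C|\xi|$. Statement (2) follows from \eqref{4.1} with $\xi=u(t_{k-1})$, $f=h_\xi$ and $g=g_\xi-\l h_\xi$.

For any pair $\{y,f\}$ satisfying the system, \eqref{2.1} gives
\begin{equation}\label{4.2}
\int_{\cI_k}\bigl((Hf,h_\xi)-(Hy,g_\xi)\bigr)=-i[y(t_{k-1}),\xi].
\end{equation}
Let $g_{k,j}$ be the functions $h_\xi$ and $g_\xi$, where $\xi$ runs through an orthonormal basis. Then (1) follows from \eqref{4.1} and from \eqref{4.2} with $\{y,f\}=\{u,\l u\}$.

Finally, if $\{y,f\}\in\tma$, then \eqref{4.2} shows that in the chosen frames $|y(t_{k-1})|\le C(\|y\|_{\cI_k}+\|f\|_{\cI_k})\to0$. So the boundary form at $b$ vanishes and $\cK=\{0\}$.
\end{proof}

\begin{remark}\label{rem4.2}
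Let the system be uniform. The proof of \eqref{4.1} and Gronwall's inequality show that $\|y\|^2_{[t-1,t]}\ge c|y(t)|^2$ for $t\ge a+1$ and all solutions with $\l=\pm i$. By \eqref{2.2}, $\pm[\eta,\eta]\ge c|\eta|^2$ on $\bH_\pm(t)$, uniformly in $t$. Hence $|\xi|\le|\xi_+|+|\xi_-|\le C|\xi|_t$. Also $|\xi|_t^2=[\xi,\xi_+-\xi_-]\le C|\xi||\xi|_t$. Thus $|\cdot|_t$ may be replaced by $|\cdot|$ in Theorem \ref{th1}.
\end{remark}

\begin{lemma}\label{lem4.3}
Let $\mu$ be a measure on $\bR$, and let $u_{\l,1},\dots,u_{\l,m}$ be solutions of \eqref{1.2} that depend measurably on $\l$. Assume that
\begin{equation}\label{4.3}
\sum_l\int|(u_{\l,l},g)_\D|^2d\mu(\l)\le C\|g\|^2_\D
\end{equation}
for all compactly supported $g$. Then for $\mu$-a.e. $\l$ all linear combinations of these solutions are tame.
\end{lemma}
\begin{proof}
By Lemma \ref{lem4.1}(1), $\int_K\sum_l\|u_{\l,l}\|^2_{\cI_k}d\mu\le C_K$ for every compact $K\subset\bR$ and all $k$. By Fatou's lemma, $\liminf k^{-1}\sum_l\|u_{\l,l}\|^2_{[a,t_k]}<\infty$ for $\mu$-a.e. $\l$.
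\end{proof}

\begin{lemma}\label{lem4.4}
Let $\l\in\bR$ and $\xi\in\bH$. Suppose that there are pairs $\{y_\e,\l y_\e+g_\e\}\in\tma$ such that, as $\e\downarrow0$,
\begin{equation}\label{4.4}
y_\e(a)\to\xi,\qquad \e\|y_\e\|_\D^2+\e^{-1}\|g_\e\|^2_\D\to0 .
\end{equation}
Then $[\xi,v(a)]=0$ for every tame solution $v$.
\end{lemma}
\begin{proof}
Let $k$ run through a sequence along which $\|v\|^2_{[a,t_k]}\le Ck$. For $j\le k$ let $f_j$ be equal to $v$ on $[a,t_{j-1}]$, to the function from Lemma \ref{lem4.1}(2) on $\cI_j$, and to zero further on. Then $\{f_j,\l f_j+g_j\}\in\tma$, where $g_j$ is supported in $\cI_j$.

Put $f=k^{-1}\sum_jf_j$ and $g=k^{-1}\sum_jg_j$. The function $f$ has compact support, $f(a)=v(a)$, and
\[
\|f\|_\D^2\le C\|v\|^2_{[a,t_k]}\le Ck,\qquad \|g\|_\D^2=k^{-2}\sum_j\|g_j\|_\D^2\le Ck^{-1}.
\]
For $\e=1/k$ the Lagrange identity gives
\[
|[y_\e(a),v(a)]|\le\|g_\e\|_\D\|f\|_\D+\|y_\e\|_\D\|g\|_\D\to0 . \qedhere
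\]
\end{proof}

\subsection{Supports of the spectral components}
\begin{proof}[Proof of Theorem \ref{th2}]
The deficiency indices were found in Lemma \ref{lem4.1}.

(1) By Lemma \ref{lem2.1}, the solutions corresponding to bases of $\bG_+$ and $\bG_-$ satisfy \eqref{4.3} with the Lebesgue measure. So for a.e. $\l$ every solution with initial value in $W(\l)$ is tame.

Let $\xi\in S(\l)$. Then $\xi=e+\Theta(\l)e$ with $|\Theta(\l)e|=|e|$. Put $y_\e=\gamma(\l+i\e)e$ and $g_\e=i\e y_\e$. By \eqref{2.4},
\[
2\e\|y_\e\|^2_\D=|e|^2-|\Theta(\l+i\e)e|^2\to0 ,
\]
so \eqref{4.4} holds. By Lemma \ref{lem4.4} every tame solution has initial value in $S(\l)^{[\perp]}=W(\l)$. Consequently, the subordinate solutions correspond to $W(\l)\cap W(\l)^{[\perp]}=S(\l)$. Their number is given by \eqref{1.5}.

(2) The space $\cL$ is the graph of a unitary operator $U:\bH_-\to\bH_+$. The space $S(\l)$ lies in the graph of $\Theta(\l)$, and $\det(I-U^*\Theta(\l))\ne0$ a.e. So $d(\l)=0$ for a.e. $\l$ by (1).

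We now use the following results of \cite[Sections 5 and 6]{AMM} for a Hamiltonian system in the limit point case. There are operator solutions $\varphi,\psi$ with $\l$-independent initial values, where $\varphi(a,\l)$ maps $\bC^p$ bijectively onto $\cL$. There is also a Nevanlinna function $m$ such that $v(\cdot,z)=\varphi(\cdot,z)m(z)+\psi(\cdot,z)$ satisfies
\begin{equation}\label{4.5}
\im z\;\|v(\cdot,z)c\|^2_\D=(\im m(z)c,c),\qquad c\in\bC^p,\quad z\notin\bR .
\end{equation}
Let $\Sigma$ be the measure of $m$. The transform $g\mapsto\int_\cI\varphi^*(t,\l)\D(t)g(t)\,dt$ is a contraction from $\LI$ onto $L^2(\Sigma)$, and it realizes the operator part of $\wt T$ as multiplication by $\l$.

Put $\sigma=\tr\Sigma$ and $D=d\Sigma/d\sigma$. The spectral multiplicity at $\l$ is $\rank D(\l)$. It therefore suffices to show that, for a.e. $\l$ with respect to the singular part $\sigma_s$, all solutions
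\begin{equation}\label{4.6}
\varphi(\cdot,\l)D(\l)c,\qquad c\in\bC^p,
\end{equation}
are subordinate.

Since the transform is a contraction, the columns of $\varphi(\cdot,\l)D(\l)^{1/2}$ satisfy \eqref{4.3} with $\mu=\sigma$. So the solutions \eqref{4.6} are tame for $\sigma$-a.e. $\l$.

Let $z=\l+i\e$ and $\theta=\tr\im m(z)$. For $\sigma_s$-a.e. $\l$ one has $\theta\to\infty$ and $\im m(z)/\theta\to D(\l)$ as $\e\downarrow0$. Put
\[
y_\e=\frac{v(\cdot,z)c-v(\cdot,\ov z)c}{2i\theta},\qquad g_\e=\e\,\frac{v(\cdot,z)c+v(\cdot,\ov z)c}{2\theta}.
\]
Then $\{y_\e,\l y_\e+g_\e\}\in\tma$ and $y_\e(a)=\varphi(a,\l)\,\im m(z)c/\theta\to\varphi(a,\l)D(\l)c$. By \eqref{4.5},
\[
\e\|y_\e\|^2_\D+\e^{-1}\|g_\e\|^2_\D\le2|c|^2/\theta\to0 .
\]
By Lemma \ref{lem4.4} the solutions \eqref{4.6} are orthogonal to all tame solutions. Hence they are subordinate.
\end{proof}

\begin{remark}\label{rem4.5}
Let $p\ne q$. After the scalar equations $\pm iy'=f$ are adjoined, the system remains balanced and Theorem \ref{th2}(2) applies to it. Every solution $v\neq0$ of such an equation is tame and has $[v,v]\ne0$. So the subordinate solutions of the enlarged system are exactly those of the original one.
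\end{remark}

The following criterion requires no regularity or uniformity with respect to $\l$.

\begin{corollary}\label{cor4.6}
Let $E\subset\bR$ be a Borel set. Suppose that for every $\l\in E$ there is a space $X_\l$ of tame solutions such that all solutions orthogonal to $X_\l$ are square integrable. Then $\wt T$ has no singular continuous spectrum on $E$.
\end{corollary}
\begin{proof}
For $\l\in E$ every subordinate solution is orthogonal to $X_\l$. So the points of $E$ with $d(\l)>0$ are eigenvalues, and there are at most countably many of them.
\end{proof}

For Sturm--Liouville equations the next statement reduces to the simplicity of the singular spectrum, due to Kac \cite{Kac}; see also \cite{Gil}.

\begin{corollary}\label{cor4.7}
Let a system be given on an open interval, and let it be definite and balanced on both sides of an interior point $a$. Then its minimal relation is self-adjoint and
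\[
\Nac(\l)=n-s_-(\l)-s_+(\l)\quad\text{a.e.},
\]
where $s_\pm(\l)$ are the dimensions of the spaces of solutions subordinate at the two endpoints. The singular spectrum is carried by the points at which some nontrivial solution is subordinate at both endpoints. Its multiplicity is at most $\min\{p,q\}$.
\end{corollary}
\begin{proof}
Reflect the left part of the interval and change the independent variable so that the two partitions coincide. We obtain a balanced system of size $2n$ with the matrix $J\oplus(-J)$ and the self-adjoint condition $y^{(1)}(a)=y^{(2)}(a)$. By \eqref{3.1} its space $S(\l)$ is the direct sum of the spaces for the two parts. Both components of a subordinate solution are subordinate. The form $[\cdot,\cdot]$ vanishes on the span of the solutions subordinate at one endpoint, so this span has dimension at most $\min\{p,q\}$. It remains to apply Theorem \ref{th2}.
\end{proof}

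\section{Square integrable perturbations}\label{s5}
By Theorem \ref{th1}, absolutely continuous spectrum requires transfer matrices that are bounded in measure. A periodic array of weak barriers has this property because the reflected waves cancel. The cancellation depends on phases. If the period is long, a very small potential is enough to make these phases random.

\begin{proof}[Proof of Theorem \ref{th3}]
Let $\l=\k^2$, $\k>0$. In the coordinates $(y,y'/\k)$ the free transfer matrix over a distance $\ell$ is the rotation $R(\k\ell)$. Let $A_\e(\k)$ be the transfer matrix of a barrier of height $\e$ and width $1$, and let $K_j=[1/j,j]$.

We construct the potentials in consecutive stages $j=1,2,\dots$. Stage $j$ consists of an interval with $V_0=V_1=0$, followed by $N$ cells. Each cell consists of a barrier of $V_0$ of height $\e$ and width $1$, followed by a gap of length $\ell$ on which $V_0=0$. We put $V_1=s_m/\ell$ on the $m$-th gap, where $0\le s_m\le T$, and $V_1=0$ elsewhere. The parameters depend on $j$ and are chosen in the following order.

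\emph{Choice of $\e$.} Uniformly in $\k\in K_j$ and $\ell\ge0$, the unperturbed cell matrix satisfies
\[
R(\k\ell)A_\e(\k)=R(\k(\ell+1))+O(\e).
\]
The rotations $R(\vartheta)$ with $|\sin\vartheta|\ge2^{-j}$ form a compact set of elliptic matrices. A matrix in $SL_2(\bR)$ close to this set is conjugate to a rotation by means of a matrix close to $I$. So we can fix $\e\in(0,j^{-3})$ such that for all $\ell\ge0$ and $m\ge1$
\begin{equation}\label{5.1}
\|(R(\k\ell)A_\e(\k))^m\|\le1+2^{-j}\quad\text{if }\k\in K_j,\ \ |\sin\k(\ell+1)|\ge2^{-j}.
\end{equation}

\emph{Choice of $N$.} Let $\vartheta_1,\vartheta_2,\dots$ be independent and uniformly distributed modulo $2\pi$, and put
\begin{equation}\label{5.2}
\Pi=R(\vartheta_N)A_\e\cdots R(\vartheta_1)A_\e .
\end{equation}
After each rotation the direction of a vector is uniformly distributed and independent of the past. So for a fixed unit vector $\xi$ the difference $\log|\Pi\xi|-\log|A_\e\xi|$ is a sum of $N-1$ independent identically distributed terms. Their mean is
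\[
\frac1{2\pi}\int_0^{2\pi}\log|A_\e R(\vartheta)\xi|\,d\vartheta=\log\frac{\|A_\e\|+\|A_\e\|^{-1}}2 .
\]
This is positive unless $A_\e(\k)$ is a rotation. For $\k\in K_j$ the latter happens only if $\sin\sqrt{\k^2-\e}=0$, that is, for finitely many $\k$. By the law of large numbers and dominated convergence we can fix $N$ such that
\begin{equation}\label{5.3}
\mathbb E\int_{K_j}\min\{1,\,j/\|\Pi\|\}\,d\k<2^{-j}.
\end{equation}

\emph{Choice of $T$.} Let $s_1,\dots,s_N$ be independent and uniformly distributed on $[0,T]$. As $T\to\infty$, the law of $\k\ell-s_m/2\k$ modulo $2\pi$ tends to the uniform law in total variation, uniformly in $\ell$ and $\k\in K_j$. So we can fix $T$ such that \eqref{5.3} holds for $\vartheta_m=\k\ell-s_m/2\k$, with a margin independent of $\ell$.

We now choose the initial interval of the stage so that it ends at a point $x_j\ge j$ beyond which $h\ge2NT$.

\emph{Choice of $\ell$.} The transfer matrix of the potential $s/\ell$ over the distance $\ell$ is $R(\k\ell-s/2\k)+o(1)$ as $\ell\to\infty$, uniformly in $\k\in K_j$ and $s\in[0,T]$. Hence for large $\ell$ the bound \eqref{5.3} holds for the true transfer matrix $\Pi_j(\k)$ of $V_0+V_1$ across the $N$ cells. We take $\ell$ so large that also $T/\ell<1/j$ and $1+x_j+N(\ell+1)\le2N\ell$. Then on these cells
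\[
(1+t)V_1(t)\le2NT\le h(t).
\]
Finally, we fix values $s_1,\dots,s_N$ for which
\begin{equation}\label{5.4}
\int_{K_j}\min\{1,\,j/\|\Pi_j(\k)\|\}\,d\k<2^{-j}.
\end{equation}

The construction is complete. Both potentials are bounded and tend to zero, so the corresponding systems are uniform.

For every $L\ge1$ and $\ell\ge0$ the set of $\k\in[0,L]$ with $|\sin\k(\ell+1)|<2^{-j}$ has measure at most $CL2^{-j}$. By the Borel--Cantelli lemma, for a.e. $\k$ the bound \eqref{5.1} applies at all large stages. Thus all solutions of the unperturbed equation are bounded for a.e. $\l>0$. So $S(\l)=\{0\}$, and \eqref{1.5} gives statement (1).

For the perturbed equation, \eqref{5.4} implies that $\|\Pi_j(\k)\|\to\infty$ for a.e. $\k$. On the set where $\Nac(\l)=1$ we have $W(\l)=\bC^2$. On this set $\|Y(t,\l)\|=\|Y(t,\l)^{-1}\|$ is bounded in measure, by Theorem \ref{th1} and Remark \ref{rem4.2}. Hence so is $\|\Pi_j\|$. Therefore the set has measure zero in $(0,\infty)$. The negative spectrum is discrete, and statement (2) follows.

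For the equation $y_{t+1}+y_{t-1}+V_ty_t=2\cos\k\;y_t$ take $K_j=[1/j,\pi-1/j]$, integer lengths, and coordinates in which the free step is $R(\k)$. A barrier occupies one site. Its matrix is the product of $R(\k)$ and a nontrivial shear $I+O(\e)$, so it is never a rotation. The phase acquired in a gap is $\k\ell+s/(2\sin\k)+o(1)$. With these changes the construction is the same. The two conclusions follow from \cite[Theorems 1.1 and 1.2]{LS}. By these theorems, the points with bounded solutions belong to an essential support of the absolutely continuous spectrum, and $\liminf\|\Pi_j\|<\infty$ a.e. on such a support.
\end{proof}

We do not know whether perturbations of order $O(1/t)$ preserve the absolutely continuous spectrum of every Schr\"odinger operator with bounded potential.

\section{Example}\label{s6}
We construct a Hamiltonian system with $n=4$, $n_\pm=2$ and $\Nac(\l)=2$ a.e. For every real $\l$ it has a solution $u$ such that $[u,u]=0$ and \eqref{1.3} holds for all solutions $v$ independent of $u$.

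Let $-iJ={\rm diag}(1,-1,1,-1)$. We use three kinds of intervals.

On a \emph{fast} interval of length $\ell$ we take $B=0$ and $\D={\rm diag}(1,1,0,0)$. Across it $y_1$ and $y_2$ are multiplied by $e^{-i\l\ell}$ and $e^{i\l\ell}$.

On a \emph{slow} interval, of length $1$, we take $B=0$ and $\D={\rm diag}(0,0,1,1)$. Across it $y_3$ and $y_4$ are multiplied by $e^{-i\l}$ and $e^{i\l}$.

On a \emph{coupling} interval, of length $1$, we take $\D=0$ and a constant $B$, chosen so as to produce one of the maps below.

Put $\alpha=\alpha_k=2^{-k}$, and define $\beta\in(0,\pi/2)$ by $\tan\beta=\sinh\alpha$. The half-line is divided into stages $k=1,2,\dots$. Stage $k$ consists of:
\begin{enumerate}
\item a fast interval of length $8^k$;
\item a slow interval;
\item the coupling $(y_1,y_4)\mapsto(y_1\cosh\alpha+y_4\sinh\alpha,\ y_1\sinh\alpha+y_4\cosh\alpha)$;
\item a fast interval of length $2k$;
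\item the coupling $(y_1,y_3)\mapsto(y_1\cos\beta-y_3\sin\beta,\ y_1\sin\beta+y_3\cos\beta)$.
\end{enumerate}
This system is definite. Since $\sum\alpha_k<\infty$, all solutions are bounded for real $\l$.

Consider the contraction $\bH_+\to\bH_-$ whose graph is $\bH_+(t)$. The inverse hyperbolic tangent of its norm can grow only in the steps (3), each time by at most $\alpha_k$. The same holds for $\bH_-(t)$. So $|\cdot|_t$ is uniformly equivalent to $|\cdot|$. Since the solutions for real $\l$ are also bounded away from zero, $S(\l)=\{0\}$.

A nontrivial solution with $\l=i$ and $y(0)\in\bH_+$ satisfies $|y_1|^2+|y_3|^2\ge[y,y]\ge c>0$. So the steps (1) and (2) of each stage contribute at least $c$ to $\|y\|^2_\D$. Hence $n_+=2$, and similarly $n_-=2$. By \eqref{1.5}, $\Nac(\l)=2$ a.e.

Let $\l$ be real and let $u$ be the solution with $u(0)=(0,0,1,1)$. A direct calculation, using $\cos\beta=1/\cosh\alpha$, shows that at the end of stage $k$
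\[
u=c_k\,(0,0,e^{-ik\l},e^{ik\l}),\qquad c_k=\prod_{j\le k}\cosh\alpha_j .
\]
On fast intervals $u_2=0$, and $u_1\neq0$ only in the steps (4), where $|u_1|\le C\alpha_k$. So the squared norm of $u$ over the first $k$ stages is $O(k)$.

Let $v$ be a solution independent of $u$. Denote by $x_k$ the value of $|v_1|$ in step (1) of stage $k$. There are three cases.

If $v_2(0)\neq0$, then $|v_2|$ is a positive constant.

If $v_2(0)=0$ and $[v,u]=0$, then $(v_3,v_4)$ is proportional to $(u_3,u_4)$ at the beginning of each stage. So $x_k^2=[v,v]$ is constant, and it is positive because $v$ is independent of $u$.

If $[v,u]\ne0$, we use the fact that the steps (3)--(5) replace $v_1$ by
\[
e^{-2ik\l}v_1-e^{-ik\l}\tanh\alpha_k\;[v,u]/c_{k-1}.
\]
This gives $x_k+x_{k+1}\ge c\,2^{-k}$.

In all cases the squared norm of $v$ over the first $k+1$ stages is at least $c\,2^k$. This proves \eqref{1.3}.

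\end{document}
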